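\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}

\def\lra{\longrightarrow}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\cU{\mathcal{U}}
\def\fE{\mathfrak{E}}
\def\ga{\gamma}
\def\la{\lambda}
\def\om{\omega}
\def\si{\sigma}
\def\vp{\varphi}
\def\rk{\operatorname{rk}}
\def\Nm{\operatorname{Nm}}
\def\Pol{\operatorname{Pol}}
\def\dist{\operatorname{dist}}
\def\pr{\operatorname{pr}}

\begin{document}

\title{The Gap in the Genera of Curves\\ on a Very General Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Much work has gone into bounding the genera of curves on abelian varieties
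with general moduli, both by degeneration and by infinitesimal Hodge theory.
For a very general polarized abelian variety, \cite{P} gives a lower bound
which is quadratic in the dimension.
The Jacobian $J$ of a very general curve $C$ of genus~$g$ behaves differently,
since it contains $C$ and its images $nC\!+\!t$ under multiplications and
translations.
By~\cite{BP}, if $g\!\ge\!4$, every curve of geometric genus $g$ on $J$
is birational to~$C$.
A gap above $g$ was conjectured in~\cite{NP} and established by
Marcucci~\cite{M}: no curve on $J$ has geometric genus strictly between
$g$ and $2g\!-\!2$.
Both \cite{BP} and \cite{M} degenerate $C$ to a nodal curve.
The argument in~\cite{M} depends on a rigidity statement which is no longer
available in genus $2g\!-\!2$.
Conjecture~5.1 in~\cite{M} asserts that this genus does not occur either,
for any $g\!\ge\!4$. It is proved there for $g\!=\!4$ and $g\!=\!5$.

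We prove Marcucci's conjecture and show that the length of the gap is in fact
of order~$g^2$.
We work over~$\C$ and view $C$ as a subvariety of $J$ by a fixed
Abel-Jacobi embedding.

\begin{thm}
\label{main_thm}
Let $C$ be a very general curve of genus $g\!\ge\!5$, with Jacobian~$J$.
Let $f\!:D\!\lra\!J$ be a nonconstant morphism from a smooth irreducible
projective curve of genus
$$p\le\max\Big(2g-2,\,\frac{(g-1)^2}{100}\Big).$$
Then $f=n\pi+t$ for some morphism $\pi\!:D\!\lra\!C$,
$n\!\in\!\Z$, and $t\!\in\!J$.
\end{thm}

\begin{crl}
\label{main_crl}
A very general Jacobian of dimension $g\!\ge\!4$ contains no curve of
geometric genus $2g\!-\!2$.
If $g\!\ge\!5$ and $\nu_g$ is the smallest geometric genus, other than~$g$,
of an irreducible curve on it, then
$$\max\Big(2g-2,\,\frac{(g-1)^2}{100}\Big)<\nu_g<\frac{5g^2}{8}.$$
\end{crl}

The upper bound comes from a classical example, the curve of pairs of points
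in the divisors of a pencil on~$C$; see for instance~\cite{I}.
Thus the exponent $2$ in Theorem~\ref{main_thm} is optimal.
We make no such claim for the constant, and the exact value of $\nu_g$
is not determined here.
The following table compares the bounds on~$\nu_g$.

\begin{center}
\begin{tabular}{||l|c|c|c|c|c|c||}
\hline\hline
$g$& 6& 10& 100& 500& 1,000& 10,000\\
\hline
lower bound of \cite{M}& 10& 18& 198& 998& 1,998& 19,998\\
\hline
new lower bound& 11& 19& 199& 2,491& 9,981& 999,801\\
\hline
genus of the example& 13& 46& 6,076& 155,376& 623,251& 62,482,501\\
\hline\hline
\end{tabular}
\end{center}

Since $C$ is very general, the curve $D$ and the map $f$ follow every
first-order deformation of~$C$.
A one-form on $C$ that vanishes on a finite set $X$ survives the Schiffer
variations at the points of~$X$, and so does its pullback to~$D$.
Wedge products of the deformed forms are new holomorphic one-forms on~$D$.
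These are the adjoint forms of~\cite{CP} and~\cite{PZ}.
Lemma~\ref{abel_lmm} shows that they satisfy a relation of the type of
Abel's theorem: their traces to $C$ vanish at prescribed points.
This relation leads to the bound $2g\!-\!2$.
It also shows that a correspondence between $C$ and $D$ of small degree
over $D$ is the graph of a map, unless $p$ is at least of order~$g^2$.
To produce such a correspondence, we use a form of the Castelnuovo-Severi
inequality for vector bundles.

Several of these techniques have close relatives in the literature.
Trace relations are converted into conditions on secant spaces of
the canonical curve in~\cite{B}.
Schiffer variations are used in~\cite{FP} to relate the rank of a normal
function to the support of a divisor representing it.
Nef classes on the square of a curve are constructed from slopes of vector
bundles in~\cite{FM}.

Section~\ref{setup_sec} fixes the notation and proves the trace relation.
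In Section~\ref{red_sec}, we state four propositions and deduce
Theorem~\ref{main_thm} and Corollary~\ref{main_crl} from them.
Each of the remaining sections proves one of the propositions.

\section{Setup and Notation}
\label{setup_sec}

The curves $C$, $D$, $D'$, $D''$ below are smooth, irreducible, and projective.
We assume that $g\!\ge\!5$ and that $[C]$ lies in no proper subvariety of
$\mathcal{M}_g$ defined over~$\overline{\Q}$.
Then $\operatorname{End}(J)\!=\!\Z$, the Clifford index of $C$ is at least two,
the canonical model of $C$ is cut out by quadrics, and the gonality of $C$ is
$$\ga=\big\lfloor (g+3)/2\big\rfloor\ge g/2+1.$$
We refer to~\cite{ACGH} for the classical facts on curves used below.
Put
$$V=H^0(K_C),\qquad V_X=H^0\big(K_C(-X)\big),\qquad R=H^0(K_C^2).$$
By Riemann-Roch,\\
(G) every effective divisor of degree at most $\ga\!-\!1$ on $C$ imposes
independent conditions on~$V$.\\
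We trivialize the fibers of $K_C$ whenever convenient.
A point $x\!\in\!C$ then gives an evaluation functional
$u(x)\!\in\!V^*\!=\!H^1(\cO_C)$.

Restriction to $C$ identifies $H^0(\Omega_J^1)$ with $V$ and $H^1(\cO_J)$
with~$V^*$.
For a morphism $f\!:D\!\lra\!J$, define $f_*\!:H^0(K_D)\!\lra\!V$ by
$$(f_*\om)(x)=\big\langle f^*u(x),\om\big\rangle,$$
where $\langle\cdot,\cdot\rangle$ is the Serre pairing.
The map $f_*$ is additive in~$f$.
If $f\!=\!\pi$ is a finite morphism to $C$, then $\pi_*$ is the usual trace.
If $f$ is nonconstant, $f^*$ is injective on $V$ and on~$V^*$, and
$f_*f^*$ is a nonzero multiple of the identity of~$V$, because
$\operatorname{End}(J)\!=\!\Z$.
If $\vp\!:D\!\lra\!D'$ is finite, let $\Nm_{\vp}f\!:D'\!\lra\!J$ be the sum of
$f$ over the fibers of~$\vp$. For any $f'\!:D'\!\lra\!J$,
\begin{equation}\label{norm_e}
(f'\circ\vp)_*=f'_*\circ\vp_*,\qquad (\Nm_{\vp}f)_*=f_*\circ\vp^*.
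\end{equation}

We need first-order deformations of many curves and maps at once.
Absolute differentials provide them in a compatible way.
By our assumption, $C$ is obtained from the generic curve by an embedding of
$\overline{\Q}(\mathcal{M}_g)$ in~$\C$.
Derivations of this field extend to~$\C$, and so the Kodaira-Spencer map
$\operatorname{Der}_{\Q}(\C)\!\lra\!H^1(T_C)\!=\!R^*$ is surjective.
Fix a $\C$-linear right inverse and view it as a map
$\Omega^1_{\C/\Q}\!\lra\!R$.
For a smooth complex variety~$S$, pushing out the sequence
$$0\lra\Omega^1_{\C/\Q}\otimes\cO_S\lra\Omega^1_{S/\Q}\lra\Omega^1_S\lra0$$
along this map gives an extension of vector bundles
$$0\lra R\otimes\cO_S\lra\cE_S\lra\Omega^1_S\lra0.$$
Every morphism $\vp\!:S'\!\lra\!S$ induces a homomorphism
$\vp^*\cE_S\!\lra\!\cE_{S'}$, which is the identity on $R$ and covers the
pullback of one-forms.
The class of $\cE_C$ in $R\!\otimes\!H^1(T_C)$ is the tautological one.
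Thus $\cE_C$ is isomorphic to the restriction to $C$ of the cotangent bundle
of~$\mathcal{M}_{g,1}$, i.e.~to the bundle with fibers
\begin{equation}\label{cot_e}
\cE_{C,y}=H^0\big(K_C^2(y)\big)\supset R,\qquad y\in C.
\end{equation}

If $X$ is a reduced divisor of degree $k\!\le\!g$ on $C$, let
$R_X\!=\!H^0(K_C^2|_X)\!\cong\!\C^k$.
For a curve $D$, pushing out $\cE_D$ along the surjection $R\!\lra\!R_X$ gives
$$0\lra R_X\otimes\cO_D\lra E_X\lra K_D\lra0.$$
We identify $\det E_X$ with~$K_D$.
The bundle $E_X$ is the fiber product over $K_D$ of the rank-two bundles
$E_x$ with $x\!\in\!X$.
Let $\eta_x\!\in\!H^1(T_D)$ be the class of~$E_x$.
A form $\om\!\in\!H^0(K_D)$ lifts to $E_x$ if and only if
$\eta_x\!\cdot\!\om\!=\!0$ in $H^1(\cO_D)$.
For $D\!=\!C$, the class $\eta_x$ is the Schiffer variation at~$x$, and
$\eta_x\!\cdot\!v\!=\!v(x)u(x)$.
The obstruction to lifting a one-form commutes with pullbacks.
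Applying this to $C\!\lra\!J$ and to $f\!:D\!\lra\!J$, we find that
\begin{equation}\label{ks_e}
\eta_x\cdot f^*v=v(x)\,f^*u(x)\qquad\forall~v\in V,~x\in C.
\end{equation}
In particular, $f^*v$ lifts to $E_X$ if $v\!\in\!V_X$.
The lift is unique up to a constant in~$R_X$.

\begin{lmm}
\label{abel_lmm}
Suppose $X\!=\!x_1\!+\!\ldots\!+\!x_k$ and $u(x_0),u(x_1),\ldots,u(x_k)$ are
linearly independent.
Let $f\!:D\!\lra\!J$ be a morphism, let $v_0,\ldots,v_k\!\in\!V_{X+x_0}$, and
let $h_i\!\in\!H^0(E_X)$ be any lift of~$f^*v_i$.
Then the form $\om\!=\!h_0\!\wedge\!\ldots\!\wedge\!h_k\!\in\!H^0(K_D)$
satisfies $(f_*\om)(x_0)\!=\!0$.
\end{lmm}

{\it Proof:}
Put $X'\!=\!X\!+\!x_0$. By~\eqref{ks_e}, each $h_i$ lifts to a section of~$E_{X'}$.
Let $\om_l$ be the wedge product of the images of these sections
in~$E_{X'-x_l}$, so that $\om_0\!=\!\om$.
Their wedge product in $E_{X'}$ is a global section of the middle term of
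$$0\lra\Lambda^{k+1}R_{X'}\otimes\cO_D\lra\Lambda^{k+1}E_{X'}
\lra\Lambda^kR_{X'}\otimes K_D\lra0.$$
Its image on the right has components $\om_0,\ldots,\om_k$ and is killed by
the connecting homomorphism. Thus
$\sum_l\pm\,\eta_{x_l}\!\cdot\!\om_l\!=\!0$ in~$H^1(\cO_D)$.
We pair this identity with $f^*v$.
The expression $\langle\eta\!\cdot\!\om,\om'\rangle$ is symmetric in $\om$
and~$\om'$, and so \eqref{ks_e} gives
$$\sum_{l=0}^k\pm\,v(x_l)\,(f_*\om_l)(x_l)=0\qquad\forall~v\in V.$$
It remains to take $v\!\in\!V_X$ with $v(x_0)\!\neq\!0$.

\section{Reduction to Four Propositions}
\label{red_sec}

From now on, $p$ denotes the genus of~$D$.

\begin{prp}
\label{small_prp}
If $p\!\le\!2g\!-\!2$ and there is a nonconstant morphism $D\!\lra\!J$,
then there is a nonconstant morphism $D\!\lra\!C$.
\end{prp}

This is proved in Section~\ref{small_sec}.
The morphism to $C$ is the Gauss map of~$D$.

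By a {\it correspondence of degree $r$ over $D$} we mean a nonempty reduced
curve $Z\!\subset\!C\!\times\!D$, of degree $r$ over~$D$, each component of
which dominates both factors.
The correspondences of degree one are the graphs of the nonconstant morphisms
$D\!\lra\!C$.

\begin{prp}
\label{corr_prp}
If there is a correspondence of degree $r$ over $D$, with
$2\!\le\!r\!\le\!g/2$, then
$$2p-2\ge(\ga+1-r)(g+1-2r).$$
\end{prp}

This is proved in Section~\ref{corr_sec}.
If $g\!\ge\!6$ and $2\!\le\!r\!\le\!(2g\!+\!3)/5$, the proposition applies, and
its right-hand side is at least $(g\!+\!14)(g\!-\!1)/50$.
Since the union of two distinct graphs has degree two, we obtain the following.

\begin{crl}
\label{corr_crl}
Suppose $g\!\ge\!6$ and $p\!\le\!(g\!-\!1)^2/100$.
Then every correspondence of degree at most $(2g\!+\!3)/5$ over $D$ is a graph.
In particular, there is at most one nonconstant morphism $D\!\lra\!C$.
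\end{crl}

\begin{prp}
\label{cs_prp}
For every curve $D$ of genus $p\!\ge\!2$, there is a morphism
$\vp\!:D\!\lra\!D'$ with the following properties.\\
(1) Either $D'$ is a point, or $D'$ is a curve and
$2\!\le\!\deg\vp\!\le\!\sqrt{p}$.\\
(2) If $P$ is a subbundle of a trivial bundle $H\!\otimes\!\cO_D$ and
$\deg P\!\ge\!2\!-\!2p$, then
$$\dim\big(P_d+P_{d'}\big)<\rk P+2\sqrt{p}$$
for a general point $(d,d')$ of each component of $D\!\times_{D'}\!D$.
\end{prp}

This statement does not involve~$C$. It is proved in Section~\ref{cs_sec}.

\begin{prp}
\label{pole_prp}
Suppose $p\!\le\!(g\!-\!1)^2/100$, $f\!:D\!\lra\!J$ is nonconstant, and
$\vp$ is as in Proposition~\ref{cs_prp}. Put
$$f_1=\begin{cases}
f,&\hbox{if $D'$ is a point};\\
(\deg\vp)f-(\Nm_{\vp}f)\circ\vp,&\hbox{if $D'$ is a curve}.
\end{cases}$$
If $f_1$ is nonconstant, then $(f_1)_*\!\in\!\C\pi_*$ for some nonconstant
morphism $\pi\!:D\!\lra\!C$.
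\end{prp}

This is proved in Section~\ref{pole_sec}.

{\it Proof of Theorem~\ref{main_thm}:}
(1) Suppose $p\!\le\!2g\!-\!2$.
A cover of $C$ of degree at least two has genus at least $2g\!-\!1$.
By Proposition~\ref{small_prp}, $D$ is therefore isomorphic to~$C$, and the claim
follows from $\operatorname{End}(J)\!=\!\Z$.\\
(2) Suppose $p\!\le\!(g\!-\!1)^2/100$. Since $p\!\ge\!g$, we have $g\!>\!100$.
We show by induction on $p$ that $f_*\!=\!c\pi_*$ for some $c\!\in\!\C$ and some
nonconstant $\pi\!:D\!\lra\!C$.
If $D'$ is a point, this is Proposition~\ref{pole_prp}. Otherwise,
$$(\deg\vp)f_*=(f_1)_*+(\Nm_{\vp}f)_*\circ\vp_*.$$
Each term on the right is zero or a multiple of the trace of a nonconstant morphism
$D\!\lra\!C$.
For the first term this is Proposition~\ref{pole_prp}.
For the second it follows from the inductive hypothesis, as the genus of $D'$
is less than~$p$.
By Corollary~\ref{corr_crl} there is at most one such morphism,
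and $f_*\!\neq\!0$. This completes the induction.\\
(3) By (2), the differentials of
$f^*,\pi^*\!:\operatorname{Pic}^0(C)\!\lra\!\operatorname{Pic}^0(D)$ differ by
the factor~$c$.
Composing with the norm of $\pi$ shows that
$c\deg\pi\!\in\!\operatorname{End}(J)\!=\!\Z$.
Thus $c$ is rational, and the map $H_1(D;\Z)\!\lra\!H_1(J;\Z)$ induced by $f$
is $c$ times the one induced by~$\pi$.
If $c$ has denominator~$N$, the image of the latter map lies in $N\,H_1(J;\Z)$.
The index of this image is at most $\deg\pi\!\le\!p\!<\!2^{2g}$, and so $N\!=\!1$.
The morphism $f\!-\!c\pi$ is then zero on $H_1$ and hence constant.

{\it Proof of Corollary~\ref{main_crl}:}
The curves $nC\!+\!t$ with $n\!\neq\!0$ have geometric genus~$g$.
For $g\!\ge\!5$, the first claim and the lower bound thus follow from
Theorem~\ref{main_thm}. The case $g\!=\!4$ of the first claim is in~\cite{M}.
For the upper bound, take a simply branched cover $C\!\lra\!\PP^1$ of
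degree~$\ga$. Its monodromy group is the full symmetric group.
The unordered pairs of points in its fibers thus form an irreducible curve in
the symmetric square of~$C$, which embeds in~$J$.
This curve has degree $\binom{\ga}{2}$ over~$\PP^1$.
Its monodromy at each of the $2g\!+\!2\ga\!-\!2$ branch points is a product of
$\ga\!-\!2$ disjoint transpositions. Its geometric genus is therefore
$$1+(\ga-2)(g+\ga-1)-\binom{\ga}{2}=
\begin{cases}(5g^2-8g+3)/8,&\hbox{if $g$ is odd};\\
(5g^2-14g+8)/8,&\hbox{if $g$ is even}.\end{cases}$$
For $g\!\ge\!5$, this number lies strictly between $g$ and~$5g^2/8$.

\section{Proof of Proposition~\ref{small_prp}}
\label{small_sec}

Let $f\!:D\!\lra\!J$ be nonconstant, with $p\!\le\!2g\!-\!2$.
Write $f_*f^*\!=\!c\cdot\mathrm{id}_V$, with $c\!\neq\!0$, and put
$$W=\ker f_*\subset H^0(K_D),\qquad \dim W=p-g\le g-2.$$
Let $L\!\subset\!K_D$ be the subsheaf generated by $f^*V$.
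It defines the Gauss map from $D$ to the projective space $\PP^{g-1}$ of lines
in~$V^*$. The image $Y$ of this map is an irreducible nondegenerate curve.
We view $C$ as a canonical curve in the same space.
It is enough to show that $Y\!=\!C$, and we assume for the rest of this section
that $Y\!\neq\!C$.

\subsection{The Adjoint Forms}

\begin{lmm}
\label{adj_lmm}
For every $x\!\in\!C$, there is a linear map
$V_x\!\lra\!H^0(E_x)$, $v\!\mapsto\!\tilde{v}$, such that $\tilde{v}$
lifts $f^*v$ and $\tilde{v}\!\wedge\!\tilde{w}\!\in\!W$ for all $v,w\!\in\!V_x$.
\end{lmm}

{\it Proof:}
(1) Start with any linear choice of lifts and put
$\Theta(v\!\wedge\!w)\!=\!f_*(\tilde{v}\!\wedge\!\tilde{w})$.
Let $A\!=\!K_C(-x)$ and let $M_A$ be the kernel of $V_x\!\otimes\!\cO_C\!\lra\!A$.
The fiber of $M_A$ at $y\!\neq\!x$ is $V_{x+y}$.
By Lemma~\ref{abel_lmm}, the homomorphism
$\Theta\!:\Lambda^2V_x\!\otimes\!\cO_C\!\lra\!K_C$ vanishes on~$\Lambda^2M_A$.
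It therefore factors through the quotient $M_A\!\otimes\!A$ and defines an element
$\psi\!\in\!\operatorname{Hom}(M_A,\cO_C(x))$.\\
(2) Since $h^0(\cO_C(x))\!=\!1$, there is an exact sequence
$$V_x^*\lra\operatorname{Hom}\big(M_A,\cO_C(x)\big)\lra
H^1\big(A^{-1}(x)\big)\lra V_x^*\otimes H^1\big(\cO_C(x)\big).$$
The last arrow is dual to the multiplication map
$H^0(A)\!\otimes\!H^0(A)\!\lra\!H^0(A^2)$.
By Theorem~1 in~\cite{GL}, a very ample line bundle $A$ with
$\deg A\!\ge\!2g\!+\!1\!-\!2h^1(A)\!-\!\operatorname{Cliff}(C)$ is normally generated.
Our $A$ satisfies both conditions, as $\operatorname{Cliff}(C)\!\ge\!2$.
Thus the last arrow is injective, $\psi$ comes from~$V_x^*$, and
$$\Theta(v\wedge w)=\psi(v)w-\psi(w)v.$$
(3) Let $e$ be the constant section of $E_x$ such that
$e\!\wedge\!\tilde{w}\!=\!f^*w$.
Replacing $\tilde{v}$ by $\tilde{v}\!-\!c^{-1}\psi(v)e$ makes $\Theta$ zero.

\begin{lmm}
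\label{restr_lmm}
Let $v\!\in\!V$ be general and let $\Gamma\!\subset\!D$ be the zero set of
$f^*v$ as a section of~$L$.
For every zero $x\!\in\!C$ of $v$, there is a nowhere zero function $c_x$
on $\Gamma$ such that
$$W|_{\Gamma}=c_x\cdot (f^*V_x)|_{\Gamma}.$$
\end{lmm}

{\it Proof:}
(1) The variety of pairs $(x,[v])$ with $v(x)\!=\!0$ is irreducible and finite
over the space of all~$[v]$.
It is thus enough to prove the claim for $x\!\in\!C\!-\!Y$ and a general
$v\!\in\!V_x$. For such $x$, the space $f^*V_x$ generates~$L$.\\
(2) The lifts of Lemma~\ref{adj_lmm} generate a subsheaf of rank two in~$E_x$.
Otherwise this subsheaf would map isomorphically onto~$L$, and all of $f^*V$
would lift to~$E_x$, contrary to~\eqref{ks_e}.
The pairs $(d,[v])$ such that $v\!\in\!V_x$ vanishes in $L_d$ form a projective
bundle over $D$ of total dimension $g\!-\!2$.
By what we have just shown, the condition $\tilde{v}(d)\!=\!0$ defines a proper
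closed subset of it. Thus, for a general $v\!\in\!V_x$, the section $\tilde{v}$
vanishes nowhere on~$\Gamma$.
Moreover, the zeros of $f^*v$ in $L$ are simple, and $L\!=\!K_D$ near~$\Gamma$.\\
(3) It follows that $\tilde{v}\!=\!c_xe$ on~$\Gamma$, with $c_x$ nowhere zero, and
$$(\tilde{v}\wedge\tilde{w})|_{\Gamma}=c_x\cdot (f^*w)|_{\Gamma}
\qquad\forall~w\in V_x.$$
So $W|_{\Gamma}$ contains $c_x\!\cdot\!(f^*V_x)|_{\Gamma}$.
A section of $L$ that vanishes on $\Gamma$ is a multiple of~$f^*v$.
The latter space thus has dimension $g\!-\!2\!\ge\!\dim W$, and the two
spaces are equal.

\subsection{The Gauss Image}

\begin{lmm}
\label{deg_lmm}
The degree of $Y$ is at least $g\!+\!1$.
\end{lmm}

{\it Proof:}
By~\eqref{ks_e}, the value of $\eta_x$ on the quadratic differential
$f^*v\cdot f^*w$ is $c\,v(x)w(x)$.
Hence every quadric that contains $Y$ also contains~$C$.
By Noether's theorem, $Y$ then imposes at least $3g\!-\!3$ conditions on quadrics.
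Thus $2\deg Y\!+\!1\!\ge\!3g\!-\!3$, which implies the claim because $g\!\ge\!5$.

\begin{lmm}
\label{rnc_lmm}
If $\Pi\!\cong\!\PP^{g-2}$ is a general hyperplane, then
$C\!\cap\!\Pi$ lies on a rational normal curve in~$\Pi$.
\end{lmm}

{\it Proof:}
(1) Let $v\!\in\!V$ be the equation of~$\Pi$ and let $x\!\neq\!x'$ be points of
$C\!\cap\!\Pi$. Put $h\!=\!c_x/c_{x'}$.
By Lemma~\ref{restr_lmm}, there is an isomorphism
$T\!:V_x/\C v\!\lra\!V_{x'}/\C v$ such that $f^*(Tw)\!=\!h\,f^*w$ on~$\Gamma$.
Choose a basis $w_1,\ldots,w_{g-2}$ for $V_x/\C v$ and form the matrix
\begin{equation}\label{matrix_e}
\begin{pmatrix}w_1&\ldots&w_{g-2}\\ Tw_1&\ldots&Tw_{g-2}\end{pmatrix}
\end{equation}
of linear forms on~$\Pi$.
Its rank is at most one at~$x$, at~$x'$, and on the image $Y\!\cap\!\Pi$ of~$\Gamma$.
By Lemma~\ref{deg_lmm} and the general position theorem, $Y\!\cap\!\Pi$ consists
of at least $g\!+\!1$ points in linearly general position.\\
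(2) We claim that every nontrivial combination of the rows of~\eqref{matrix_e}
has linearly independent entries.
If not, then for some $\la\!\in\!\C$ the map $w\!\mapsto\!Tw\!-\!\la w$ has a kernel
of dimension $m\!\ge\!1$. Since $V_x\!\neq\!V_{x'}$, we have $m\!\le\!g\!-\!3$.
The points of $\Gamma$ with $h\!=\!\la$ map into the common zero set of the forms
$Tw\!-\!\la w$, which is a~$\PP^m$.
The other points of $\Gamma$ map into the common zero set of the kernel, which is
a~$\PP^{g-2-m}$.
Both are proper subspaces of~$\Pi$. Thus $Y\!\cap\!\Pi$ has at most
$(m\!+\!1)\!+\!(g\!-\!1\!-\!m)\!=\!g$ points, a contradiction.\\
(3) A $2\!\times\!n$ matrix of linear forms on $\PP^n$ with the property in~(2)
drops rank exactly along a rational normal curve.
Furthermore, $n\!+\!3$ points of $\PP^n$ in linearly general position lie on only
one such curve; see Lectures~1 and~9 in~\cite{H}.
The curve defined by~\eqref{matrix_e} is therefore independent of $x$ and~$x'$,
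and so it contains all of $C\!\cap\!\Pi$.

A quadric containing $C$ meets the curve of Lemma~\ref{rnc_lmm}, whose degree is
$g\!-\!2$, in at least $2g\!-\!2$ points. It thus contains that curve.
This is impossible, since $C$ is cut out by quadrics.
Hence $Y\!=\!C$, and Proposition~\ref{small_prp} is proved.

\section{Proof of Proposition~\ref{corr_prp}}
\label{corr_sec}

Let $Z$ be the given correspondence and $Z_d\!\subset\!C$ its fiber over $d\!\in\!D$.
Replacing $D$ by the normalization of its image in the $r$th symmetric product of $C$
does not increase~$p$. We can thus assume that $d\!\mapsto\!Z_d$ is birational onto
its image.
Let $a$ be the degree of $Z$ over~$C$, and let $D_x$ be the set of points $d$ with
$x\!\in\!Z_d$.
Define $f\!:D\!\lra\!J$ by summing the points of~$Z_d$.
Then $f_*$ is the pullback to the normalization of $Z$ followed by the trace to~$C$.
For a general $x$, the set $D_x$ has $a$ elements, and
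$(f_*\om)(x)$ is a linear combination of the values $\om(d)$, $d\!\in\!D_x$,
with nonzero coefficients.

Choose a finite cover $\tilde{D}\!\lra\!D$ over which $Z$ splits into the graphs of
maps $y_1,\ldots,y_r\!:\tilde{D}\!\lra\!C$.
Call $d\!\in\!D$ {\it good} if, at the points over~$d$, the cover and the maps $y_i$
are unramified and the values of the maps $y_i$ are distinct.
All but finitely many points are good.

\begin{lmm}
\label{theta_lmm}
Let $X$ be a reduced divisor of degree less than~$r$.
For $v\!\in\!V_X$, there are lifts $\hat{v}\!\in\!H^0(E_X)$ of $f^*v$ such that,
at every good point $d$ with $Z_d\!\cap\!X\!=\!\emptyset$,
\begin{equation}\label{theta_e}
\hat{v}(d)=\sum_{y\in Z_d}v(y)\,\theta_y
\end{equation}
for some vectors $\theta_y\!\in\!E_{X,d}$ independent of~$v$.
If a good point $d$ and a set of $m$ points of $Z_d$ are fixed, and $X$ is general
of degree $m\!-\!1$, then the corresponding $m$ vectors $\theta_y$ form a basis
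for~$E_{X,d}$.
\end{lmm}

{\it Proof:}
(1) In terms of~\eqref{cot_e}, the spaces $H^0(K_C^2(y\!-\!X))$, taken modulo
$H^0(K_C^2(-X))$, give a lift of $K_C(-X)$ to the bundle $E_X$ on~$C$.
Thus $v\!\in\!V_X$ has a lift $\tilde{v}$ on~$C$, whose value at $y\!\notin\!X$ is the
class of any element of $H^0(K_C^2(y\!-\!X))$ with polar part~$v(y)$.
The section $\sum y_i^*\tilde{v}$ lifts the pullback of $f^*v$ to~$\tilde{D}$.
Lifts differ by constants, so this section is the pullback of a lift $\hat{v}$ on~$D$.\\
(2) At a good point~$d$, the pullback maps identify $\cE_{D,d}$ with $H^0(K_C^2(y))$
for each $y\!\in\!Z_d$, by the identity on~$R$.
Fix $\epsilon\!\in\!\cE_{D,d}\!-\!R$ and let $q_y\!\in\!H^0(K_C^2(y))$ correspond to it.
The differential $q_y$ has a pole at~$y$, and we trivialize the fiber of $K_C$ at $y$
by its polar part.
Then \eqref{theta_e} holds with
$$\theta_y=\epsilon-q_y|_X\in\C\epsilon\oplus R_X=E_{X,d}.$$
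The differentials $q_y$ have their poles at different points.
For a fixed $y_0\!\in\!Z_d$, the differences $q_y\!-\!q_{y_0}$ with $y\!\neq\!y_0$ are
therefore linearly independent.
Any $m\!-\!1$ of them remain so after restriction to $m\!-\!1$ general points of~$C$.
This implies the last claim.

\begin{lmm}
\label{upper_lmm}
$2p\!-\!2\ge a(g\!+\!1\!-\!2r)$.
\end{lmm}

{\it Proof:}
Fix a good point $d_0$. Choose a general $X$ of degree $r\!-\!1$, and then a general $X'$
of degree $g\!+\!1\!-\!2r$.
Since $r\!\le\!\ga\!-\!1$, (G) shows that the divisor $Z_{d_0}\!+\!X\!+\!X'$, of
degree~$g$, imposes independent conditions on~$V$.
Let $v_1,\ldots,v_r$ be a basis for $V_{X+X'}$ and put
$$\om=\hat{v}_1\wedge\ldots\wedge\hat{v}_r\in H^0(\det E_X)=H^0(K_D).$$
By Lemma~\ref{theta_lmm}, $\om(d_0)\!\neq\!0$.
The sets $D_x$ with $x\!\in\!X'$ are disjoint, and each consists of $a$ good points $d$
with $Z_d\!\cap\!X\!=\!\emptyset$.
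At each of these points the term $y\!=\!x$ in~\eqref{theta_e} is zero for all~$v_i$,
and so $\om(d)\!=\!0$. The claim follows by counting the zeros of~$\om$.

\begin{lmm}
\label{lower_lmm}
$a\ge\ga\!+\!1\!-\!r$.
\end{lmm}

{\it Proof:}
Suppose $a\!+\!r\!\le\!\ga$.
Let $x\!\in\!C$ be general and $D_x\!=\!\{d_1,\ldots,d_a\}$.
These points are good and the sets $Z_{d_i}$ are distinct.
For each $i\!\ge\!2$, choose $z_i\!\in\!Z_{d_i}\!-\!Z_{d_1}$.
The set $\Sigma\!=\!Z_{d_1}\!\cup\!\{z_2,\ldots,z_a\}$ has at most $\ga\!-\!1$ points.
Let $X$ be general of degree $r\!-\!2$.
By~(G) and the inequality $\ga\!+\!r\!-\!3\!\le\!g$, the divisor $\Sigma\!+\!X$ imposes
independent conditions on~$V$.
We can thus find $v_1,\ldots,v_{r-1}\!\in\!V_{X+x}$ that vanish at $z_2,\ldots,z_a$ and
have linearly independent restrictions to $Z_{d_1}\!-\!\{x\}$. Put
$$\om=\hat{v}_1\wedge\ldots\wedge\hat{v}_{r-1}\in H^0(\det E_X)=H^0(K_D).$$
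By Lemma~\ref{theta_lmm}, $\om(d_1)\!\neq\!0$.
If $i\!\ge\!2$, the terms $y\!=\!x$ and $y\!=\!z_i$ in~\eqref{theta_e} vanish at~$d_i$.
At most $r\!-\!2$ terms remain, and so $\om(d_i)\!=\!0$.
Therefore $(f_*\om)(x)\!\neq\!0$, contrary to Lemma~\ref{abel_lmm}.

Proposition~\ref{corr_prp} follows from Lemmas~\ref{upper_lmm} and~\ref{lower_lmm}.

\section{Proof of Proposition~\ref{cs_prp}}
\label{cs_sec}

Let $\la\!>\!0$.
Call a subbundle $Q$ of a trivial bundle $H\!\otimes\!\cO_D$ {\it $\la$-bounded} if every
nonzero quotient bundle of $Q$ has slope at least $-\la$ and every nonzero subbundle of
$(H\!\otimes\!\cO_D)/Q$ has slope at most~$\la$.
The next lemma extends the proof of the Castelnuovo-Severi inequality by intersection
theory on a product of curves.

\begin{lmm}
\label{nef_lmm}
Suppose $D$ is a curve of any genus~$p$, $Q$ is $\la$-bounded, and the map
$d\!\mapsto\!Q_d$ from $D$ to the Grassmannian is birational onto its image.
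Then $\la\!\ge\!1$ and $p\!\le\!(\la\!-\!1)^2$.
\end{lmm}

{\it Proof:}
Put $N\!=\!(H\!\otimes\!\cO_D)/Q$.
The natural map $\pr_1^*Q\!\lra\!\pr_2^*N$ on $D\!\times\!D$ vanishes at $(d,d')$ if and
only if $Q_d\!=\!Q_{d'}$. It thus defines a homomorphism
\begin{equation}\label{nef_e}
\pr_1^*Q\otimes\pr_2^*N^*\lra\cO(-\Delta),
\end{equation}
whose restriction to the diagonal $\Delta$ is the differential of the map to the
Grassmannian.
By birationality, \eqref{nef_e} is surjective outside a finite set.
Let $B$ be the normalization of an irreducible curve in $D\!\times\!D$, of degrees $b_1$
and $b_2$ over the factors.
In characteristic zero, the minimal Harder-Narasimhan slope is additive under tensor
products and is multiplied by the degree under finite pullbacks; see Section~6.4
in~\cite{L}.
The source of~\eqref{nef_e} thus has minimal slope at least $-\la(b_1\!+\!b_2)$ on~$B$.
Since \eqref{nef_e} is nonzero on~$B$, we get $\Delta\!\cdot\!B\!\le\!\la(b_1\!+\!b_2)$.
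In other words, the real class $\alpha\!=\!\la(F_1\!+\!F_2)\!-\!\Delta$ is nef, where $F_1$
and $F_2$ are the fibers of the projections. Hence
$$0\le\alpha\cdot F_1=\la-1,\qquad 0\le\alpha^2=2(\la-1)^2-2p.$$

For subspaces $P$ and $Q$ of a vector space, put
$$\dist(P,Q)=\dim(P+Q)-\dim(P\cap Q).$$
This is a metric on the set of subspaces.
For subbundles, we apply it to the generic fibers.

\begin{lmm}
\label{approx_lmm}
For every subbundle $P\!\subset\!H\!\otimes\!\cO_D$, there is a $\la$-bounded subbundle
$Q\!\subset\!H\!\otimes\!\cO_D$ such that $\dist(P,Q)\!\le\!-(\deg P)/\la$.
\end{lmm}

{\it Proof:}
The degree of a subbundle of a trivial bundle is a nonpositive integer.
We can thus choose $Q$ that maximizes $\deg Q\!-\!\la\dist(P,Q)$.
Comparing $Q$ with $P$ gives the bound on the distance.
Comparing it with any other subbundle $Q'$, and using the triangle inequality, gives
$$\deg Q'-\deg Q\le\la\dist(Q,Q').$$
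The cases $Q'\!\subset\!Q$ and $Q'\!\supset\!Q$ are the two conditions in the
definition of $\la$-boundedness.

{\it Proof of Proposition~\ref{cs_prp}:}
(1) Take $\la\!=\!\sqrt{p}$.
For a $\la$-bounded subbundle $Q$ of any trivial bundle, let $k_Q\!\subset\!\C(D)$ be the
function field of the image of $d\!\mapsto\!Q_d$.
By Lemma~\ref{nef_lmm}, $k_Q\!\neq\!\C(D)$.
A direct sum $Q_1\!\oplus\!Q_2$ of $\la$-bounded subbundles is $\la$-bounded, and its field
is the compositum of $k_{Q_1}$ and~$k_{Q_2}$.
If all these fields equal~$\C$, let $D'$ be a point.
Otherwise choose $Q_0$ for which $b\!=\![\C(D)\!:\!k_{Q_0}]$ is minimal.
Then $k_{Q_0}$ contains every~$k_Q$. Let $\vp\!:D\!\lra\!D'$ be the corresponding cover,
of degree $b\!\ge\!2$.
The bundle $Q_0$ is the pullback of a $(\la/b)$-bounded subbundle on~$D'$, which defines
a birational map. Thus $b\!\le\!\la$, by Lemma~\ref{nef_lmm}.\\
(2) Given $P$, choose $Q$ as in Lemma~\ref{approx_lmm}.
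By~(1), $Q_d\!=\!Q_{d'}$ whenever $\vp(d)\!=\!\vp(d')$.
For a general point $(d,d')$ of a component of $D\!\times_{D'}\!D$, we conclude that
$$2\big(\dim(P_d+P_{d'})-\rk P\big)=\dist(P_d,P_{d'})\le2\dist(P,Q)
\le\frac{2(2p-2)}{\sqrt{p}}<4\sqrt{p}.$$

\section{Proof of Proposition~\ref{pole_prp}}
\label{pole_sec}

\subsection{Polar Divisors}

In this subsection, $D$ is any curve and $f\!:D\!\lra\!J$ is any morphism.
Let $M$ be the kernel of $V\!\otimes\!\cO_C\!\lra\!K_C$; its fiber at $x$ is~$V_x$.
We work on $C\!\times\!D$ and omit pullbacks from the notation.
Pushing out $\cE_D$ along $R\!\otimes\!\cO\!\lra\!K_C^2$ gives an extension
$$0\lra K_C^2\lra\fE\lra K_D\lra0,$$
whose restriction to $x\!\times\!D$ is~$E_x$.
A linear retraction $\cE_{D,d}\!\lra\!R$ induces a retraction
$\fE|_{C\times d}\!\lra\!K_C^2$.

A {\it lift for $f$} is a homomorphism $\si\!:M\!\lra\!\fE$ that covers the restriction of
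$f^*\!:V\!\otimes\!\cO\!\lra\!K_D$ to~$M$.
Such lifts exist. Indeed, by~\eqref{ks_e}, the map $M\!\lra\!H^0(K_D)\!\otimes\!\cO_C$
takes values in the subsheaf $(\pr_{C*}\fE)/K_C^2$, and a retraction at one point of $D$
splits the inclusion $K_C^2\!\subset\!\pr_{C*}\fE$.

Suppose $\cU\!\subset\!V\!\otimes\!\cO_D$ is a subbundle of corank at most $\ga\!-\!2$ such
that\\
(U) the map $f^*\!:\cU\!\lra\!K_D$ is zero, and $\si$ vanishes on $M\!\cap\!\cU$.\\
Generically, $M\!+\!\cU\!=\!V\!\otimes\!\cO$.
Thus $\si$ extends to a unique rational homomorphism $\tilde\si$ from $V\!\otimes\!\cO$ to
$\fE$ that vanishes on~$\cU$, and $\tilde\si$ covers~$f^*$.
Let $Z$ be the polar divisor of~$\tilde\si$.

\begin{lmm}
\label{polar_lmm}
The divisor $Z$ is finite over $D$, of degree at most the corank of~$\cU$. Furthermore,\\
(a) if $f$ is nonconstant, some component of $Z$ dominates~$C$;\\
(b) if $\pi\!:D\!\lra\!C$ is nonconstant and no component of $Z$ other than the graph of
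$\pi$ dominates~$C$, then $(f_*\om)(x)\!=\!0$ for a general $x\!\in\!C$ and every
$\om\!\in\!H^0(K_D)$ that vanishes on~$\pi^{-1}(x)$.
\end{lmm}

{\it Proof:}
(1) Let $v$ be a nowhere zero section of $\cU$ over an open subset of~$D$.
For $w\!\in\!V$, denote by $w/v$ the ratio of the images of $w$ and $v$ in~$K_C$. Then
\begin{equation}\label{ext_e}
\tilde\si(w)=\si\big(w-(w/v)v\big).
\end{equation}
Thus $Z$ contains no curve $C\!\times\!d$, and its fiber over $d$ is contained in the base
divisor of $\cU_d\!\subset\!V$.
By~(G), the base divisor of a subspace of codimension $m\!\le\!\ga\!-\!2$ has degree at
most~$m$.\\
(2) Let $x\!\in\!C$ be general and $w(x)\!=\!1$.
The restriction of $\tilde\si(w)$ to $x\!\times\!D$ is a rational lift of $f^*w$ to~$E_x$,
with poles bounded by $Z_x\!=\!Z|_{x\times D}$.
By~\eqref{ks_e},
\begin{equation}\label{supp_e}
f^*u(x)\in\ker\big(H^1(\cO_D)\lra H^1(\cO_D(Z_x))\big).
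\end{equation}
If $f$ is nonconstant, then $f^*u(x)\!\neq\!0$ and so $Z_x\!\neq\!0$. This proves~(a).\\
(3) In case~(b), $Z\!=\!m\Gamma_{\pi}\!+\!B\!\times\!D$, where $\Gamma_{\pi}$ is the graph
and $B$ is an effective divisor on $C$ of degree at most $\ga\!-\!2\!<\!2g\!-\!2$.
The homomorphism $V\!\otimes\!\cO\!\lra\!\fE(Z)|_Z$ induced by $\tilde\si$ vanishes on~$M$,
because $\si$ is regular. It takes values in $K_C^2(Z)|_Z$, because $f^*$ is regular.
It is thus a section of $K_C(Z)|_Z$.
If $m\!\ge\!1$, the restriction of this section to $\Gamma_{\pi}$ is nonzero, since $m$ is
the exact order of the pole. On the other hand,
$$K_C(Z)|_{\Gamma_{\pi}}\cong\pi^*\big(K_C^{1-m}(B)\big)$$
has negative degree if $m\!\ge\!2$.
Hence $m\!\le\!1$, and (b) follows from~\eqref{supp_e} by Serre duality.

\begin{lmm}
\label{trace_lmm}
Let $\pi\!:D\!\lra\!C$ be a finite morphism of degree less than~$\ga$, and let
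$\tau\!:H^0(K_D)\!\lra\!V$ be a linear map.
Suppose $(\tau\om)(x)\!=\!0$ for a general $x\!\in\!C$ and every $\om$ that vanishes
on~$\pi^{-1}(x)$. Then $\tau\!\in\!\C\pi_*$.
\end{lmm}

{\it Proof:}
Since $D$ covers~$C$, its gonality is at least~$\ga$.
Every scheme-theoretic fiber of $\pi$ therefore imposes independent conditions
on~$H^0(K_D)$, i.e.~$H^0(K_D)\!\otimes\!\cO_C\!\lra\!\pi_*K_D$ is surjective.
By assumption, $\tau\!:H^0(K_D)\!\otimes\!\cO_C\!\lra\!K_C$ vanishes on the kernel of this
map. It thus defines an element of $\operatorname{Hom}(\pi_*K_D,K_C)$.
By duality for~$\pi$, this space is $H^0(\cO_D)\!=\!\C$, and it is spanned by the trace.

\subsection{Pairs of Points}

We now assume the hypotheses of Proposition~\ref{pole_prp}, and fix a lift $\si$ for~$f$.
Put $\rho\!=\!\lfloor(g\!+\!4)/5\rfloor$. Since $g\!\le\!p\!\le\!(g\!-\!1)^2/100$, we have
$g\!>\!100$ and
\begin{equation}\label{rho_e}
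3\rho+1<g,\qquad \rho\le\ga-2,\qquad 2\rho-1\le\frac{2g+3}{5},\qquad
1+2\sqrt{p}\le\frac{g+4}{5}.
\end{equation}
For $d\!\in\!D$, let $\delta_d\!:M\!\lra\!K_C^2$ be the composite of $\si|_{C\times d}$ with
a retraction at~$d$.
A change of retraction adds to $\delta_d$ the restriction to $M$ of a map of the form
\begin{equation}\label{change_e}
V\otimes\cO_C\lra K_C^2,\qquad w\mapsto(f^*w)(d)\,q,\quad\hbox{with}~q\in R.
\end{equation}
Call a subspace $U\!\subset\!V$ {\it admissible} for $(d,d')$ if its codimension is at
most~$\rho$, the forms in $f^*U$ vanish at $d$ and~$d'$, and
$\delta_d\!-\!\delta_{d'}$ vanishes on $M\!\cap\!(U\!\otimes\!\cO_C)$.
This does not depend on the retractions.

\begin{lmm}
\label{adm_lmm}
A general point $(d,d')$ of each component of $D\!\times_{D'}\!D$ has an admissible
subspace $U(d,d')$, which can be chosen to depend rationally on~$(d,d')$.
\end{lmm}

{\it Proof:}
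(1) For $x\!\in\!C$, let $\ell_x\!\subset\!V^*$ be the annihilator of the space of all
$v\!\in\!V_x$ such that some lift of $f^*v$ to $E_x$ vanishes at both $d$ and~$d'$.
Thus $u(x)\!\in\!\ell_x$.
An element $v\!\in\!V_x$ is killed by $\ell_x$ if and only if $f^*v$ vanishes at $d$
and~$d'$, and $\delta_d(v)\!=\!\delta_{d'}(v)$ at~$x$.\\
(2) Put $k\!=\!2\rho\!+\!1$ and let $X$ be general of degree~$k$.
Let $H\!\subset\!H^0(E_X)$ be the preimage of~$f^*V_X$. It has dimension~$g$ and generates a
subsheaf of $E_X$ of full rank $k\!+\!1$, hence of degree at most $2p\!-\!2$.
The dual of this subsheaf is a subbundle $P\!\subset\!H^*\!\otimes\!\cO_D$.
For general $d$, the fiber $P_d$ is the annihilator of the sections vanishing at~$d$.
The sections in $H$ that vanish at both $d$ and $d'$ correspond bijectively to the elements
of $V$ killed by all $\ell_x$ with $x\!\in\!X$.
By Proposition~\ref{cs_prp} and~\eqref{rho_e},
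\begin{equation}\label{span_e}
\dim\sum_{x\in X}\ell_x=\dim\big(P_d+P_{d'}\big)\le k+\rho<g.
\end{equation}
Since $\vp$ does not depend on~$X$, this holds for a general pair consisting of $X$
and~$(d,d')$. We can thus fix a general $(d,d')$ first and let $X$ vary.\\
(3) Let $a_n$ be the dimension of the sum of $n$ general spaces~$\ell_x$.
The differences $a_{n+1}\!-\!a_n$ are nonincreasing in~$n$.
They are positive for $n\!<\!k$, because $a_n\!<\!g$ and the vectors $u(x)$ span~$V^*$.
By~\eqref{span_e}, at most $\rho$ of the first $k$ differences exceed one.
Thus there is $m\!\le\!\rho$ such that
$$a_n=n+m\qquad\hbox{if}~~\rho\le n\le2\rho+1.$$
Let $\Lambda_1$ and $\Lambda_2$ be the sums of the spaces $\ell_x$ over two general sets of
$\rho$ points. Then $\Lambda\!=\!\Lambda_1\!\cap\!\Lambda_2$ has dimension~$m$.
For a general $x$, we have $u(x)\!\notin\!\Lambda_1\!+\!\Lambda_2$ and
$\ell_x\!\subset\!\Lambda_i\!+\!\C u(x)$ for $i\!=\!1,2$.
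It follows that $\ell_x\!\subset\!\Lambda\!+\!\C u(x)$.\\
(4) Let $U$ be the annihilator of~$\Lambda$. For a general~$x$, the space $U\!\cap\!V_x$ is
killed by~$\ell_x$, and two such spaces span~$U$. By~(1), $U$ is admissible.
Keeping the two sets of $\rho$ points fixed makes $U$ depend rationally on~$(d,d')$.

If $U$ is admissible for $(d,d')$, then $\delta_d\!-\!\delta_{d'}$ extends to a rational
homomorphism $s_{d,d'}$ from $V\!\otimes\!\cO_C$ to $K_C^2$ that vanishes on~$U$.
Let $\Pol(d,d')\!\subset\!C$ be its set of poles.
As in~\eqref{ext_e}, the extension is determined by its vanishing on any one nonzero
element of~$U$, and its poles are base points of~$U$.
Since $3\rho\!<\!g$, any three subspaces of codimension at most $\rho$ have a nonzero
common element.
Thus $s_{d,d'}$ does not depend on~$U$, and $s_{d,d''}\!=\!s_{d,d'}\!+\!s_{d',d''}$ whenever
all three are defined.
A change of retraction adds the regular map~\eqref{change_e} to it, and so does not affect
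the poles.
Therefore $\Pol(d,d')$ is well-defined and symmetric, $\Pol(d,d)\!=\!\emptyset$, and
\begin{equation}\label{pol_e}
\big|\Pol(d,d')\big|\le\rho,\qquad
\Pol(d,d'')\subset\Pol(d,d')\cup\Pol(d',d'').
\end{equation}

\subsection{Construction of the Map to $C$}

By Riemann-Hurwitz, any finite morphism $D\!\lra\!C$ has degree at most
$(p\!-\!1)/(g\!-\!1)\!<\!\ga$.
In view of Lemma~\ref{trace_lmm}, the next lemma completes the proof of
Proposition~\ref{pole_prp}.

\begin{lmm}
\label{map_lmm}
There is a nonconstant morphism $\pi\!:D\!\lra\!C$ such that $((f_1)_*\om)(x)\!=\!0$ for a
general $x\!\in\!C$ and every $\om\!\in\!H^0(K_D)$ that vanishes on~$\pi^{-1}(x)$.
\end{lmm}

{\it Proof:}
(1) Suppose $D'$ is a point, so that $f_1\!=\!f$. Fix a general $d_0\!\in\!D$.
The spaces $U(d,d_0)$ of Lemma~\ref{adm_lmm} extend to a subbundle
$\cU\!\subset\!V\!\otimes\!\cO_D$, which satisfies~(U) for the lift $\si\!-\!\delta_{d_0}$.
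By Lemma~\ref{polar_lmm}, the components of the polar divisor that dominate $C$ form a
correspondence of degree at most $\rho$ over~$D$.
By Corollary~\ref{corr_crl}, it is the graph of a morphism~$\pi$.
The claim now follows from Lemma~\ref{polar_lmm}(b).\\
(2) From now on, $D'$ is a curve and $b\!=\!\deg\vp$.
Let $D''$ be the normalization of a component of $D\!\times_{D'}\!D$ other than the
diagonal, with projections $\alpha,\beta\!:D''\!\lra\!D$. Put
$$f''=f\circ\alpha-f\circ\beta,\qquad \si''=\alpha^*\si-\beta^*\si.$$
Then $\si''$ is a lift for~$f''$.
Let $z\!=\!(d,d')$ be a general point of~$D''$.
The pullback maps identify $\cE_{D,d}$ and $\cE_{D,d'}$ with~$\cE_{D'',z}$.
If we use the same retraction for all three, the composite of $\si''|_{C\times z}$ with it
is $\delta_d\!-\!\delta_{d'}$.
The spaces $U(d,d')$ thus extend to a subbundle on $D''$ that satisfies~(U) for~$\si''$.
Let $Z''\!\subset\!C\!\times\!D''$ be the resulting polar divisor.
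The support of its fiber over $z$ is $\Pol(d,d')$. Finally,
\begin{equation}\label{sum_e}
f_1=\sum_{D''}\Nm_{\alpha}f''.
\end{equation}
(3) Let $F$ be a general fiber of~$\vp$ and let $y\!\in\!C$.
By~\eqref{pol_e}, the condition $y\!\notin\!\Pol(d,d')$ is an equivalence relation on~$F$.
For $d\!\in\!F$, let $S_d$ be the set of points $y$ for which the class of $d$ has at most
$b/2$ elements.
Each $y\!\in\!S_d$ lies in $\Pol(d,d')$ for at least $b/2$ points $d'\!\in\!F$. Thus
$$\frac{b}{2}\,|S_d|\le(b-1)\rho,\qquad\hbox{and so}\qquad |S_d|\le2\rho-1.$$
Of two distinct classes, at least one has at most $b/2$ elements. Hence
\begin{equation}\label{petal_e}
\Pol(d,d')\subset S_d\cup S_{d'}\qquad\forall~d,d'\in F.
\end{equation}
(4) Over a dense open subset of~$D$, the sets $S_d$ are the fibers of a constructible subset
$S\!\subset\!C\!\times\!D$.
Since $f_1$ is nonconstant, so is one of the maps $f''$ in~\eqref{sum_e}.
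By Lemma~\ref{polar_lmm}(a) and~\eqref{petal_e}, $S$ dominates~$C$.
The components of its closure that dominate $C$ thus form a correspondence of degree at
most $2\rho\!-\!1$ over~$D$.
By~\eqref{rho_e} and Corollary~\ref{corr_crl}, this is the graph of a morphism
$\pi\!:D\!\lra\!C$.
By~\eqref{petal_e} again, for every~$D''$, a component of $Z''$ that dominates $C$ is the
graph of $\pi\!\circ\!\alpha$ or of~$\pi\!\circ\!\beta$.\\
(5) The image of $(\pi,\vp)\!:D\!\lra\!C\!\times\!D'$ is a correspondence of degree at most
$b\!\le\!\sqrt{p}\!<\!g/10$ over~$D'$. The genus of $D'$ is less than~$p$.
By Corollary~\ref{corr_crl}, applied to~$D'$, this correspondence is a graph.
Thus $\pi$ factors through~$\vp$, and $\pi\!\circ\!\alpha\!=\!\pi\!\circ\!\beta$ on
every~$D''$.\\
(6) Let $x\!\in\!C$ be general and let $\om$ vanish on~$\pi^{-1}(x)$.
Then $\alpha^*\om$ vanishes on $(\pi\!\circ\!\alpha)^{-1}(x)$.
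By (4) and~(5), Lemma~\ref{polar_lmm}(b) applies to every~$D''$.
Together with~\eqref{norm_e} and~\eqref{sum_e}, it gives
$$\big((f_1)_*\om\big)(x)=\sum_{D''}\big(f''_*\alpha^*\om\big)(x)=0.$$

\end{document}
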